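\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\s}{\mathfrak s}
\newcommand{\bS}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\vol}{\mathrm v}
\newcommand{\scal}{\mathrm{scal}}

\title{Genuinely equivariant Floer spectra of Seifert rational homology 3-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

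\begin{document}

\begin{abstract}
We determine the Seiberg--Witten Floer spectrum of every Seifert fibered rational homology $3$-sphere, in every $\mathrm{Spin}^c$ structure, up to genuine equivalence for the full group of symmetries of the fibration. The proof deforms the Seiberg--Witten flow to an explicit finite-dimensional one. As a consequence, the $S^1\times\Z_p$-equivariant comparison map of Kang--Park--Taniguchi is an $S^1\times\Z_p$-equivariant stable homotopy equivalence.
\end{abstract}

\maketitle

\section{Introduction}

Dai--Sasahira--Stoffregen \cite{DSS} showed that for an almost rational plumbed $3$-manifold, Manolescu's Floer spectrum \cite{Man03} can be read off from N\'emethi's graded root \cite{Nem}, as an $S^1$-spectrum and as a $\mathrm{Pin}(2)$-spectrum. Seifert manifolds have further symmetries. For the subgroup $\Z_p$ of the Seifert circle, with $p$ prime, Kang--Park--Taniguchi \cite[Theorem 1.1]{KPT25} built an $S^1\times\Z_p$-equivariant lattice spectrum and a map $\cT_{S^1\times\Z_p}$ from it to the Floer spectrum, and proved that this map is an equivalence once $\Z_p$ is forgotten. That determines Borel cohomology, but on fixed points it gives only the mod $p$ information of Smith theory. The same limitation applies to the $O(2)$-equivariant map of \cite{KPT24}, and to the $\mathrm{Pin}(2)\times\Z_2$-equivariant model in \cite{KPT26}, where the authors stress that they do not claim an equivariant equivalence.

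In this paper we compute the equivariant homotopy type itself, for all symmetries at once. Give $Y$ a Seifert metric $g$ (Section~\ref{sec:dirac}), and let $\cG$ be the group of all linear and antilinear lifts, to the spinor bundle of $\s$, of orientation-preserving isometries that preserve the fibration. When the base is $S^2$, this group contains a torus $T=S^1\times S^1$ generated by the constant gauge transformations and the Seifert action. It contains $\mathrm{Pin}(2)$ when $\s$ is self-conjugate. It also contains real structures and lifts of the symmetries of the base that preserve $\s$.

Suppose that $Y$ is the circle bundle of an orbifold line bundle $N$ of negative degree over a genus zero orbifold $\Sigma$. Then $\s$ determines orbifold line bundles $E_w$, indexed by a coset of $\Z$ in $\R$, with $E_{w+1}=E_w\otimes N^{-1}$. Keep only the weights $|w|<\Lambda$, for a large $\Lambda$, and put
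\begin{equation}\label{eq:model}
V_\theta=\bigoplus_{w>\theta}H^0(\Sigma,E_w)\oplus\bigoplus_{w<\theta}H^1(\Sigma,E_w),\qquad
\cV=\bigcup_{\theta\in\R}V_\theta,\qquad
\cH_\cG(Y,\s)=\Sigma^{-V_0}\cV^+ .
\end{equation}
Thus $\cV$ is a finite union of linear subspaces, which $\cG$ permutes. As a $T$-spectrum, $\cH_\cG(Y,\s)$ is determined up to suspension by N\'emethi's $\Delta$-sequence. Its restriction to $S^1\times\Z_p$ is the lattice spectrum of \cite{KPT25}. Our main result is the following.

\begin{thm}\label{thm:main}
Let $Y$ be a Seifert fibered rational homology $3$-sphere with a Seifert metric $g$, and let $\s$ be any $\mathrm{Spin}^c$ structure.
\begin{enumerate}
\item If the base is $S^2$ and the Euler number is negative, there is a $\cG$-equivariant stable homotopy equivalence
\[
SWF_\cG(Y,\s,g)\simeq\Sigma^{-Q}\,\cH_\cG(Y,\s),
\]
where $Q$ is the finite sum of Dirac eigenspaces specified in Definition~\ref{def:model}.
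\item If the base is $S^2$ and the Euler number is positive, then $SWF_\cG(Y,\s,g)$ is the Spanier--Whitehead dual of the spectrum of $-Y$ given by \textup{(1)}, desuspended by the kernel of the Dirac operator.
\item If the base is $\R P^2$, then $SWF_\cG(Y,\s,g)$ is the sphere of a virtual $\cG$-representation.
\end{enumerate}
\end{thm}

In particular one may restrict to $S^1\times\Z_m$ for any $m\geq1$, with no condition on $|H_1(Y;\Z)|$ or on the multiplicities of the fibers. The theorem also settles the status of the comparison map.

\begin{thm}\label{thm:comparison}
The map $\cT_{S^1\times\Z_p}$ of \cite{KPT25} is an $S^1\times\Z_p$-equivariant stable homotopy equivalence.
\end{thm}

By equivariant geometrization, no hypothesis on the action is needed for finite groups.

\begin{cor}\label{cor:finite}
Let a finite group $K$ act smoothly on a Seifert fibered rational homology $3$-sphere, preserving the orientation. Let $G$ be the group of linear and antilinear lifts of elements of $K$ to the spinor bundle of a $\mathrm{Spin}^c$ structure. Up to suspension by a virtual representation, the $G$-equivariant Floer spectrum is $S^0$, a spectrum of the form \eqref{eq:model}, or the dual of such a spectrum.
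\end{cor}

A genuine equivalence computes fixed-point spectra. In Section~\ref{sec:fixed} we show that the fixed points for a lift of $\Z_m$ give the Floer spectrum of the manifold underlying the orbifold $Y/\Z_m$. Hence the orbifold knot invariant of \cite{KPT25} is a sphere for the torus knot $T_{a,b}$ and every prime $p\nmid ab$. We also show that the real Floer homotopy types \cite{KMT} of Montesinos links of nonzero determinant are wedges of spheres.

The proof of Theorem~\ref{thm:main} uses neither a plumbing nor a surgery triangle. We switch off the coupling between the spinor and every $1$-form except the connection form $\eta$ of the fibration. Since $\eta$ is an eigenform of $*d$, the cancellation in the Weitzenb\"ock formula survives along this deformation, and the Conley index does not change. The limiting flow can be analyzed by hand, and its unstable set lies over $\cV$.

Several ingredients come from earlier work. The shifted Dirac operator and the splitting argument in Lemma~\ref{lem:vanish} are due to Mrowka--Ozsv\'ath--Yu \cite{MOY}; see also Nicolaescu \cite{Nic}. Their description of the critical points was used by Stoffregen \cite{Sto} and Montague \cite{Mon} to obtain structural results on the equivariant spectrum. Switching off the whole nonlinear term is Manolescu's method for positive scalar curvature \cite{Man03}. A description of the lattice spectrum by sheaf cohomology appears in \cite[Theorem 1.3]{DSS}. The $S^1$-equivariant case of Theorem~\ref{thm:main}(3) is due to Baraglia--Hekmati \cite{BH26}. Our method needs a fibration, and we make no claim about plumbed manifolds that are not Seifert fibered.

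\section{Background materials}

\subsection{Notations}\label{sec:notation}

Throughout, $(Y,g)$ is a closed connected oriented Riemannian $3$-manifold with $b_1(Y)=0$ and volume $\vol$. Inner products are real, and unmarked norms are $L^2$-norms.

The spinor bundle is $\bS$, and Clifford multiplication satisfies $\rho(*a)=-\rho(a)$ for $1$-forms $a$. We fix a $\mathrm{Spin}^c$ connection $\nabla$ that is flat on the determinant line, with Dirac operator $D$. For a real $1$-form $A$ put $\nabla_A=\nabla+iA$ and $D_A=D+\rho(iA)$. The real $1$-form $q(\phi)$ is defined pointwise by $\langle q(\phi),a\rangle=\frac12\langle\phi,\rho(ia)\phi\rangle$. It has length $\frac12|\phi|^2$, and it is coclosed wherever $D_A\phi$ is a real multiple of $\phi$. The Weitzenb\"ock formula $D_A^2=\nabla_A^*\nabla_A+\frac14\scal-\rho(i{*}dA)$ gives
\begin{equation}\label{eq:W}
\|D_A\phi\|^2=\|\nabla_A\phi\|^2+\tfrac14\int\scal\,|\phi|^2-2\langle *dA,q(\phi)\rangle .
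\end{equation}

A \emph{symmetry} is a unitary or antiunitary automorphism of $\bS$ which covers an orientation-preserving isometry $f$, preserves $\nabla$, and intertwines Clifford multiplication by real forms. It acts on $1$-forms by $f_*$ in the unitary case and by $-f_*$ in the antiunitary case. The symmetries form a compact Lie group.

Let $\cC=\ker d^*\oplus\Gamma(\bS)$, with the $L^2_k$-norm defined by $l=(*d,D)$, for a fixed $k\ge4$. Let $h=h(\phi)$ be the function of mean zero for which $q(\phi)-dh$ is coclosed. The Seiberg--Witten flow on $\cC$ is the flow of $-(l+c)$, where
\[
(l+c)(a,\phi)=\bigl(*da+q(\phi)-dh,\ D_a\phi+ih\phi\bigr).
\]
Let $\cC^\mu_\lambda$ be the sum of the eigenspaces of $l$ for eigenvalues in $(\lambda,\mu]$, and let $p^\mu_\lambda$ be the projection onto it. For a closed group $G$ of symmetries, let $I^\mu_\lambda$ be the $G$-equivariant Conley index of a large ball for the flow of $-(l+p^\mu_\lambda c)$ on $\cC^\mu_\lambda$. Following \cite{Man03,BH24}, put
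\[
SWF_G(Y,\s,g)=\Sigma^{-\cC^0_\lambda}I^\mu_\lambda\qquad(\lambda\ll0\ll\mu).
\]
Another invariant metric changes this by the sphere of a virtual representation. The metric-independent spectrum of \cite{KPT25} is a further formal suspension.

We use the following standard facts. The equivariant Conley index of a flow on a locally compact metric space is invariant under continuation and turns products into smash products. For a smooth flow on a representation it has the type of a finite $G$-CW complex. See \cite{Flo,Geb} and \cite[Section 5]{Man03}. Vector fields are tacitly cut off outside a large ball. If the union of all bounded trajectories is compact, we call its Conley index the \emph{index of the flow}. Finally, by Whitehead's theorem, a map of finite based $G$-CW complexes that induces an isomorphism on the integral cohomology of every fixed set is a $G$-homotopy equivalence after two suspensions.

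\subsection{The Dirac operator of a Seifert metric}\label{sec:dirac}

A \emph{Seifert metric} is one for which the fibers are tangent to a unit Killing field $\xi$, defined locally up to sign, whose dual form $\eta$ satisfies
\[
*d\eta=2\kappa\eta\qquad\text{for a constant }\kappa .
\]
Every Seifert fibration has such metrics \cite{Sco,MOY}. We write $a_H$ for the part of a $1$-form $a$ that is pointwise orthogonal to $\eta$.

Put $\sigma=-\rho(i\eta)$, and let $\bS_0$ and $\bS_1$ be its $+1$ and $-1$ eigenbundles. Let $L_\xi=\nabla_\xi-\frac14\rho(d\eta)$ be the spinorial Lie derivative, and put $Z=-iL_\xi$. Let $D^H$ be the part of $D$ that anticommutes with $\sigma$. Since $\xi$ is Killing and the determinant line is flat, $Z$ commutes with $D$ and $\sigma$, and hence with $D^H$. Put
\[
D^\circ_A=D_A+\kappa/2,\qquad Z_A=Z+A(\xi),\qquad D^H_A=D^H+\rho(iA_H),\qquad D^\circ=D^\circ_0 .
\]
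The operators $\sigma Z_A$ and $D_A^H$ are self-adjoint and do not depend on the sign of $\xi$.

\begin{lem}\label{lem:dirac}
We have $D^\circ_A=-\sigma Z_A+D^H_A$, and
\begin{equation}\label{eq:split}
\|D_A^\circ\psi\|^2=\|Z_A\psi\|^2+\|D^H_A\psi\|^2-2\langle(*dA)_H,q(\psi)\rangle .
\end{equation}
\end{lem}

\begin{proof}
From $D\rho(\eta)+\rho(\eta)D=\rho(d\eta)-2\nabla_\xi$ and $\rho(d\eta)=-2i\kappa\sigma$, the part of $D$ commuting with $\sigma$ is
\[
\tfrac12\sigma(D\sigma+\sigma D)=-\kappa+i\sigma\nabla_\xi=-\kappa/2-\sigma Z .
\]
This gives the first claim. Next, $[Z_A,D^H_A]=\rho\bigl(L_\xi A_H-(d(A(\xi)))_H\bigr)=\rho(\iota_\xi dA)$. So the anticommutator of $-\sigma Z_A$ and $D_A^H$ is
\[
-\sigma[Z_A,D^H_A]=i\rho(\eta\wedge\iota_\xi dA)=-\rho\bigl(i(*dA)_H\bigr),
\]
which gives \eqref{eq:split}.
\end{proof}

\subsection{The lattice model}\label{sec:model}

Suppose that the base $\Sigma$ is orientable, so that it has genus zero and $\xi$ is globally defined. Scale $g$ so that a regular fiber has length $2\pi$, and orient $\Sigma$ by $*\eta$. Then $Y$ is the circle bundle of an orbifold line bundle $N$ of degree $-\kappa\,\mathrm{area}(\Sigma)/\pi\neq0$. Assume that this degree is negative, that is, $\kappa>0$.

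The automorphism $\exp(2\pi L_\xi)$ is a constant scalar $e^{2\pi iw_0}$. We call the elements of $w_0+\Z$ \emph{weights}. For a weight $w$, the operator $L_\xi-iw$ generates a circle action on $\bS_0$, whose quotient is an orbifold line bundle $E_w$. We have $E_{w+1}=E_w\otimes N^{-1}$. On the $w$-eigenspace of $Z$, the operator $D^H$ is the operator $\sqrt2(\bar\partial+\bar\partial^*)$ of $E_w$ \cite[Section 5]{MOY}. Therefore
\[
\cK^j_w:=\{\psi\in\Gamma(\bS_j)\mid Z\psi=w\psi,\ D^H\psi=0\}\cong H^j(\Sigma,E_w)\qquad(j=0,1).
\]
These are the cohomology groups of a line bundle on $\C P^1$. So \emph{for each $w$, at most one of $\cK^0_w$ and $\cK^1_w$ is nonzero}. Moreover $\cK^0_w=0$ for $w\ll0$, and $\cK_w^1=0$ for $w\gg0$.

\begin{defn}\label{def:model}
Choose $\Lambda>0$ such that $\pm\Lambda$ are not weights, $\cK^0_w=0$ for $w<-\Lambda$, and $\cK^1_w=0$ for $w>\Lambda$. Put $\cK=\bigoplus_{|w|<\Lambda}(\cK^0_w\oplus\cK^1_w)$. Define $V_\theta\subset\cK$, $\cV$ and $\cH_\cG(Y,\s)$ by \eqref{eq:model}. Let $Q$ be the sum of the eigenspaces of $D$ for eigenvalues in $[-\kappa/2,0]$.
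\end{defn}

An element of $\cG$ commutes with $D^H$ and sends $(\sigma,Z,\eta)$ to $\pm(\sigma,Z,\eta)$. It therefore sends $V_\theta$ to $V_{\pm\theta}$, and so preserves $\cV$ and $V_0$. Increasing $\Lambda$ multiplies $\cV$ and $V_0$ by the same representation, so $\cH_\cG(Y,\s)$ is independent of $\Lambda$.

We now make the $T$-action explicit. Normalize $w_0$ to be the least weight with $\cK^0_{w_0}\ne0$, and take $\Lambda>|w_0|$. Let $(z,e^{i\vartheta})\in T$ act by $z\exp(\vartheta(L_\xi-iw_0))$. Then $T$ acts on $\cK^j_{w_0+n}$ through the character $\C_n\colon(z,\zeta)\mapsto z\zeta^n$. Let $x_1,\dots,x_\nu$ be the orbifold points, of orders $p_1,\dots,p_\nu$, and let $x_0$ be a regular point. Write
\[
N=\cO\Bigl(e_0x_0+\sum q_lx_l\Bigr),\qquad E_{w_0}=\cO\Bigl(a_0x_0+\sum a_lx_l\Bigr),\qquad 0\le q_l,a_l<p_l .
\]
By Riemann--Roch,
\begin{equation}\label{eq:Delta}
\Delta(n):=\dim_\C\cK^0_{w_0+n}-\dim_\C\cK^1_{w_0+n}=1+a_0-ne_0+\sum_l\Bigl\lfloor\frac{a_l-nq_l}{p_l}\Bigr\rfloor .
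\end{equation}
Our choice of $w_0$ says that $a_0\ge0$ and that $\Delta(n)\le0$ for $n<0$. This is N\'emethi's normalization, and \eqref{eq:Delta} is his $\Delta$-sequence \cite[Section 11]{Nem}, \cite[Section 2.3]{KPT25}.

Put $V[n]=V_{w_0+n-1/2}$. For the weights retained, one of $V[n]$ and $V[n+1]$ contains the other, and
\begin{equation}\label{eq:step}
V[n+1]-V[n]=-\Delta(n)\,\C_n\in R(T).
\end{equation}
We have $\cV=V[0]\cup\dots\cup V[J]$ as soon as $\Delta(n)\geq0$ for all $n\ge J$. For each $\phi\in\cK$, the set $\{\theta\mid\phi\in V_\theta\}$ is an interval. Hence $V[n+1]$ meets $V[0]\cup\dots\cup V[n]$ exactly in $V[n]\cap V[n+1]$. It follows that $\cV^+$ is the homotopy colimit of the zigzag of inclusions between the spheres $V[0]^+,\dots,V[J]^+$. This is the construction of \cite[Section 5.4]{KPT25}, with labels in $\Z$ instead of $\Z_p$.

\section{Decoupling the Seiberg--Witten flow}

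We treat three cases together, each with an orthogonal projection $\Pi$ on $1$-forms.
\begin{itemize}
\item[(O)] The metric is a Seifert metric, the base is orientable, and $\Pi$ is the projection onto $\R\eta$.
\item[(N)] The metric is a Seifert metric, the base is nonorientable, and $\Pi=0$.
\item[(P)] The metric has $\scal\ge0$ and $\Pi=0$. Here we put $\kappa=0$ and $D_A^\circ=D_A$, and $\cG$ denotes the group of all symmetries.
\end{itemize}
In every case $\Pi$ commutes with $*d$ and with $\cG$, and it vanishes on exact forms.

\subsection{A vanishing lemma}

\begin{lem}\label{lem:vanish}
Let $\gamma\ge0$, and let $(A,\psi)$ be a smooth solution of
\[
D^\circ_A\psi=0,\qquad(1-\Pi){*}dA+\gamma q(\psi)=0,\qquad\Pi q(\psi)=0 .
\]
Then $\psi=0$.
\end{lem}

\begin{proof}
In case (P), \eqref{eq:W} shows that $\nabla_A\psi=0$. Then $q(\psi)$ is parallel, and it vanishes because $b_1(Y)=0$.

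In the other cases write $q_H=q(\psi)_H$. We have $(*dA)_H=-\gamma q_H$, so \eqref{eq:split} gives $Z_A\psi=0$ and $D^H_A\psi=0$. Locally write $\psi=\psi_0+\psi_1$ with $\psi_j\in\bS_j$. Each component satisfies both equations. So $\psi_0+e^{i\vartheta}\psi_1$ lies in the kernel of $D^\circ_A$ for every $\vartheta$, and $q(\psi_0+e^{i\vartheta}\psi_1)$ is coclosed.

Varying $\vartheta$ fixes the vertical part of this form and rotates its horizontal part. Hence $q_H$ and its rotation $*(\eta\wedge q_H)$ are both coclosed. Since $d\eta\wedge q_H=0$, the second statement says that $\eta\wedge dq_H=0$. Also $Z_A\psi=0$ implies $\iota_\xi dq_H=L_\xi q_H=0$. Thus the globally defined form $q_H$ is harmonic, and so it is zero.

Now $|q_H|=|\psi_0||\psi_1|$. In case (O), unique continuation for the Dirac equation shows that $\psi_0\equiv0$ or $\psi_1\equiv0$. The condition $\Pi q(\psi)=0$ says that $\|\psi_0\|=\|\psi_1\|$, so both vanish. In case (N), one of the components vanishes on the connected double cover on which $\xi$ is defined. The deck transformation exchanges the components, so again both vanish.
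\end{proof}

\subsection{The deformation}

Let $(r,t)$ run along the path that goes from $(0,1)$ to $(1,1)$ with $t=1$, and then to $(1,0)$ with $r=1$. All constants $C$ below are independent of $(r,t)$. Put
\[
P_t=t+(1-t)\Pi,\qquad A=P_ta,\qquad D^r_A=D_A+r\kappa/2 ,
\]
and consider the functional
\[
\cL(a,\phi)=\tfrac12\langle a,*da\rangle+\tfrac12\langle\phi,D^r_A\phi\rangle,\qquad
\nabla\cL=\bigl(*da+P_tq(\phi),\ D^r_A\phi\bigr).
\]
It is invariant under $(a,\phi)\mapsto(a-df,e^{itf}\phi)$. Adding to $\nabla\cL$ the infinitesimal transformation with $f=th(\phi)$ gives a $\cG$-equivariant vector field on $\cC$:
\[
\cX_{r,t}(a,\phi)=\bigl(*da+P_tq(\phi)-t\,dh,\ D^r_A\phi+it^2h\phi\bigr).
\]
We have $\cX_{0,1}=l+c$. Along a trajectory $\dot x=-\cX_{r,t}(x)$, with time coordinate $\tau$, we have $\frac d{d\tau}\cL=-\|\nabla\cL\|^2$.

\begin{prop}\label{prop:coercive}
For all smooth $(a,\phi)\in\cC$,
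\[
\|a\|^2_{L^2_1}+\|\phi\|^2\le C\bigl(1+\|\nabla\cL(a,\phi)\|^2\bigr).
\]
\end{prop}

\begin{proof}
Since $P_t$ is self-adjoint and commutes with $*d$, we have $\langle *da,P_tq\rangle=\langle *dA,q\rangle$. The cross terms therefore cancel in \eqref{eq:W}:
\[
\|{*}da+P_tq(\phi)\|^2+\|D_A\phi\|^2=\|da\|^2+\|P_tq(\phi)\|^2+\|\nabla_A\phi\|^2+\tfrac14\int\scal\,|\phi|^2 .
\]
Consequently
\begin{equation}\label{eq:energy}
\|da\|^2+\|P_tq(\phi)\|^2+\|\nabla_A\phi\|^2\le2\|\nabla\cL\|^2+C\|\phi\|^2 .
\end{equation}
As $\|a\|_{L^2_1}\le C\|da\|$, it suffices to bound $\|\phi\|^2$. If this fails, there is a sequence of parameters and configurations with $R=\|\phi\|\to\infty$ and $\|\nabla\cL\|/R\to0$. We omit the index of the sequence. Put $\psi=\phi/R$. By \eqref{eq:energy},
\[
\|da\|\le CR,\qquad\|P_tq(\psi)\|\le C/R,\qquad\|\nabla_A\psi\|\le C .
\]
The last bound, with the Kato and Sobolev inequalities, gives $\|\psi\|_{L^4}\le C$. The middle bound gives $\Pi q(\psi)\to0$. Since $\|P_tq(\psi)\|\ge t\|q(\psi)\|\ge t/(2\sqrt\vol)$, it also gives
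\[
tR\le C .
\]
In particular $t\to0$, so eventually $r=1$. Write $A=s\eta+B$ with $B=t(1-\Pi)a$, the term $s\eta$ being absent in cases (N) and (P). Then $\|B\|_{L^2_1}\le CtR\le C$.

We claim that $s$ is bounded in case (O). The components $\psi_j$ satisfy $\|\nabla_A\psi_j\|\le C$, and hence $\|D_A\psi_j\|\le C$. So \eqref{eq:W} bounds
\[
\langle *dA,q(\psi_j)\rangle=-(-1)^j\kappa s\|\psi_j\|^2+\langle *dB,q(\psi_j)\rangle .
\]
The last term is at most $\|dB\|\,\|\psi\|_{L^4}^2\le C$ in absolute value. Since $\kappa\ne0$ and $\|\psi_0\|^2+\|\psi_1\|^2=1$, the claim follows.

Thus $A$, and then $\psi$, are bounded in $L^2_1$. Pass to a subsequence along which they converge weakly in $L^2_1$ and strongly in $L^4$, and along which $(tR)^2\to\gamma$. We have $\|D^\circ_A\psi\|\le\|\nabla\cL\|/R\to0$. Also
\[
*dB+(tR)^2(1-\Pi)q(\psi)=t(1-\Pi)\bigl(*da+P_tq(\phi)\bigr),
\]
and the right side has norm at most $(tR)\|\nabla\cL\|/R\to0$. So the limit solves the equations of Lemma~\ref{lem:vanish}, with $d^*A=0$ and $\|\psi\|=1$. It is smooth by elliptic regularity, which contradicts that lemma.
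\end{proof}

\begin{prop}\label{prop:bounded}
There is $R>0$ such that, for all $(r,t)$, every trajectory of $-\cX_{r,t}$ that is defined on $\R$ and bounded in $L^2_k$ lies in the open $L^2_k$-ball $B(R)$.
\end{prop}

\begin{proof}
Such a trajectory is smooth, by the bootstrapping described at the end of the proof.

\smallskip
\noindent\emph{The $L^2$-bound.} The function $\cL$ is bounded and monotone along the trajectory. So there are times tending to $\pm\infty$ at which $\|\nabla\cL\|\le1$. At these times $|\cL|\le C$, by Proposition~\ref{prop:coercive}. Hence $\int_\R\|\nabla\cL\|^2\le C$. Applying the proposition again gives
\[
\int_{\tau_0}^{\tau_0+1}\bigl(\|a\|^2+\|\phi\|^2\bigr)\,d\tau\le C\qquad\text{for all }\tau_0 .
\]
Since $\bigl|\frac d{d\tau}\|\phi\|^2\bigr|=2|\langle\phi,D_A^r\phi\rangle|\le\|\phi\|^2+\|\nabla\cL\|^2$, we get $\|\phi(\tau)\|\le C$ for all $\tau$. In particular $|\Pi q(\phi)|\le C$ pointwise.

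\smallskip
\noindent\emph{The pointwise bound.} Put $\nabla_\tau=\partial_\tau+it^2h$. The flow equations give
\[
(\nabla_\tau+D^r_A)\phi=0,\qquad\dot A-t^2dh+*dA=-P_t^2q(\phi).
\]
Apply $-\nabla_\tau+D^r_A$ to the first equation, and use $[\nabla_\tau,D_A]=\rho(i(\dot A-t^2dh))$. The result is
\[
(-\nabla_\tau^2+\nabla_A^*\nabla_A)\phi+r\kappa D_A\phi+\tfrac14(\scal+r^2\kappa^2)\phi+\rho\bigl(iP_t^2q(\phi)\bigr)\phi=0 .
\]
Take the pointwise inner product with $\phi$. Since $P_t^2=t^2+(1-t^2)\Pi$, the last term contributes
\[
2t^2|q(\phi)|^2+2(1-t^2)\langle\Pi q(\phi),q(\phi)\rangle\ge-C|\phi|^2 .
\]
The first-order term is absorbed by $|\nabla_A\phi|^2$. Hence $d^*d|\phi|^2\le C|\phi|^2$ on $\R\times Y$. The local maximum estimate for subsolutions \cite[Theorem 9.20]{GT} and the $L^2$-bound now give $|\phi|\le C$ everywhere.

\smallskip
\noindent\emph{Higher derivatives.} Fix $p>4$, and work on cylinders of fixed length, which we shrink at each step. The operators $\Pi$ and $q(\phi)\mapsto dh$ act on each slice and are bounded on $L^p_j$. The equations $d^*a=0$ and $\dot a+*da=-P_tq(\phi)+t\,dh$ form the elliptic system $d^*\oplus d^+$ for $a$, with right side bounded in $L^p$. So $a$ is bounded in $L^p_1\subset C^0$. The function $h$ is bounded too, and the Dirac equation then bounds $\phi$ in $L^p_1$. Since $L^p_j$ is an algebra for $j\ge1$, iteration bounds $(a,\phi)$ in every $L^p_j$, uniformly in the position of the cylinder.
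\end{proof}

\begin{cor}\label{cor:continuation}
For $\lambda\ll0\ll\mu$, the space $I^\mu_\lambda$ is $\cG$-homotopy equivalent to the Conley index of $\overline{B(2R)}\cap\cC^\mu_\lambda$ for the flow of $-p^\mu_\lambda\cX_{1,0}$.
\end{cor}

\begin{proof}
By continuation, it suffices to show that trajectories of $-p_\lambda^\mu\cX_{r,t}$ that stay in $\overline{B(2R)}$ lie in $B(R)$, for all $(r,t)$. This is \cite[Proposition 3]{Man03} with parameters, and we recall the argument.

The map $\cX_{r,t}-l\colon L^2_k\to L^2_k$ is jointly continuous and is bounded on bounded sets. Suppose that $x_n$ are such trajectories, with cutoffs tending to infinity and $\|x_n(0)\|_{L^2_k}\ge R$. Apply variation of constants on the eigenspaces of $l$ with eigenvalue of absolute value at least $1$. Since $\int_0^\infty\sup_{y\ge1}y^{1/2}e^{-y\tau}\,d\tau<\infty$, this bounds $x_n$ uniformly in $L^2_{k+1/2}$. Also $\dot x_n$ is bounded in $L^2_{k-1}$. So a subsequence converges in $L^2_k$, locally uniformly in time, to a bounded trajectory of some $-\cX_{r,t}$. Its norm at time $0$ is at least $R$, contradicting Proposition~\ref{prop:bounded}.
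\end{proof}

\section{The equivariant Floer homotopy type}

\subsection{Reduction to a finite-dimensional flow}\label{sec:reduction}

Assume case (O), with $\kappa>0$. Take $\Lambda$ large, with $\pm\Lambda$ outside the spectrum of $D^\circ$ and the set of weights. Put $\lambda=-\Lambda-\kappa/2$ and $\mu=\Lambda-\kappa/2$. The spinor part of $\cC^\mu_\lambda$ is then the spectral subspace on which $(D^\circ)^2<\Lambda^2$. The operator $(D^\circ)^2=Z^2+(D^H)^2$ commutes with $\sigma$, $Z$ and $D^H$. Therefore
\[
\cC^\mu_\lambda=\R\eta\oplus W\oplus\cK\oplus M,
\]
where $W$ consists of forms orthogonal to $\eta$, and $M$ is a space of spinors preserved by these three operators on which $D^H$ is invertible. All four summands are $\cG$-invariant.

Write $a=s\eta+b$ and $m(\phi)=\langle\sigma\phi,\phi\rangle$. The flow of $-\cX_{1,0}$ is
\begin{equation}\label{eq:limit}
\dot s=-2\kappa s+\frac{m(\phi)}{2\vol},\qquad\dot b=-{*}db,\qquad\dot\phi=\sigma(Z+s)\phi-D^H\phi .
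\end{equation}
It preserves $\cC^\mu_\lambda$. By Proposition~\ref{prop:bounded} and Corollary~\ref{cor:continuation}, $I^\mu_\lambda$ is the index of the flow \eqref{eq:limit} on $\cC^\mu_\lambda$. Its restriction to $\R\eta\oplus\cK$ is the \emph{model flow}
\begin{equation}\label{eq:toy}
\dot s=-2\kappa s+\frac{m(\phi)}{2\vol},\qquad\dot\alpha_w=(w+s)\alpha_w,\qquad\dot\beta_w=-(w+s)\beta_w,
\end{equation}
where $\alpha_w\in\cK^0_w$ and $\beta_w\in\cK^1_w$ are the components of $\phi$. Let $I$ be the index of the model flow. Let $W^-$ and $M^-$ be the negative spectral subspaces of $*d$ on $W$ and of $D^\circ$ on $M$.

\begin{lem}\label{lem:massive}
There is a $\cG$-homotopy equivalence $I^\mu_\lambda\simeq(W^-\oplus M^-)^+\wedge I$.
\end{lem}

\begin{proof}
Write $\phi=\phi_\cK+\phi_M$. For $u\in[0,1]$, modify \eqref{eq:limit} by replacing $m(\phi)$ with $m(\phi_\cK)+u\,m(\phi_M)$, and by letting
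\[
\dot\phi_M=\sigma(Z+us)\phi_M-D^H\phi_M .
\]
These flows are $\cG$-equivariant. Since $\sigma(Z+us)$ and $D^H$ are self-adjoint and anticommute,
\[
\tfrac d{d\tau}\langle\phi_M,D^H\phi_M\rangle=-2\|D^H\phi_M\|^2 .
\]
On a bounded trajectory the right side is integrable, so $\phi_M\to0$ along sequences of times tending to $\pm\infty$. The monotone function $\langle\phi_M,D^H\phi_M\rangle$ is then identically zero, and so $\phi_M\equiv0$. Clearly $b\equiv0$ as well.

The union of the bounded trajectories is therefore the same compact set for all $u$. At $u=0$ the flow is the product of \eqref{eq:toy} with the hyperbolic linear flow of $-(*d,D^\circ)$ on $W\oplus M$.
\end{proof}

\subsection{The Conley index of the model flow}

The closed $\cG$-invariant set $\R\eta\times\cV$ is invariant under \eqref{eq:toy}. We compute the index there first.

\begin{lem}\label{lem:restricted}
The index of the model flow restricted to $\R\eta\times\cV$ is $\cG$-homotopy equivalent to $\cV^+$.
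\end{lem}

\begin{proof}
For $u\in[0,1]$ consider the $\cG$-equivariant flow
\[
\dot s=-2\kappa s+\frac{u\,m(\phi)}{2\vol},\qquad\dot\phi=u\,\sigma(Z+s)\phi+(1-u)\phi .
\]
It preserves each $\R\eta\times V_\theta$. For $u=1$ it is the model flow. For $u=0$ it contracts $\R\eta$ and dilates the cone $\cV$, so its index is $\cV^+$. It remains to bound the bounded trajectories $x=(s,\phi)$ uniformly in $u$.

Each one lies in $\R\eta\times V_\theta$ for one of finitely many $\theta\in w_0+\frac12+\Z$. On such a $V_\theta$ we have $\langle\sigma(Z-\theta)\phi,\phi\rangle\ge\frac12\|\phi\|^2$. Hence $F=\frac12\|\phi\|^2-\vol(s+\theta)^2$ satisfies
\[
\dot F=u\langle\sigma(Z-\theta)\phi,\phi\rangle+(1-u)\|\phi\|^2+4\kappa\vol\,s(s+\theta)\ \ge\ \epsilon|x|^2-C
\]
for some $\epsilon>0$. The closure of the trajectory is compact and invariant. At the points of this set where $F$ is largest and smallest we have $\dot F=0$, and so $|x|\le C$ there. Thus $|F|\le C$ along the whole trajectory. Integrating the inequality gives $\int_{\tau_0}^{\tau_0+1}|x|^2\le C$ for all $\tau_0$. Since $|\dot x|\le C(1+|x|^2)$, we conclude that $|x|\le C$.
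\end{proof}

\begin{prop}\label{prop:index}
There is a $\cG$-map $\cV^+\to I$ that is a $\cG$-homotopy equivalence after two suspensions.
\end{prop}

\begin{proof}
We first show that a point whose backward orbit under \eqref{eq:toy} is bounded lies in $\R\eta\times\cV$. Suppose that $\alpha_w\ne0$ and $\beta_{w'}\ne0$. Then $w\ne w'$, because $\cK^0_w$ and $\cK^1_w$ are not both nonzero. Along the orbit, $\|\alpha_w\|\,\|\beta_{w'}\|$ is a positive multiple of $e^{(w-w')\tau}$. Boundedness as $\tau\to-\infty$ forces $w>w'$. So some $\theta$ lies below all the weights of $\alpha$ and above all the weights of $\beta$, which means that $\phi\in V_\theta$.

The rest is a continuity argument familiar from shape theory; compare \cite{RS}. Let $(\mathcal N,\mathcal N')$ be a $\cG$-invariant index pair for the model flow, and put $X=\mathcal N/\mathcal N'$. Intersecting with $\R\eta\times\cV$ gives an index pair for the restricted flow. Its quotient $X'\subset X$ is $\cG$-homotopy equivalent to $\cV^+$, by Lemma~\ref{lem:restricted}.

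The flow induces a continuous equivariant semiflow $\varphi_\tau$ on the compact space $X$, and it preserves $X'$. The compact sets $\varphi_\tau(X)$ decrease with $\tau$. Each inclusion $\varphi_\tau(X)\subset X$ is a $\cG$-homotopy equivalence, with inverse $\varphi_\tau$. By continuity of \v Cech cohomology, the inclusion of $X_\infty=\bigcap_\tau\varphi_\tau(X)$ in $X$ induces an isomorphism on the \v Cech cohomology of every fixed set. The same holds for $X'_\infty\subset X'$.

A point of $X_\infty$ other than the base point has its whole backward orbit in $\mathcal N\smallsetminus\mathcal N'$. By the first paragraph, $X_\infty=X'_\infty$. Thus $X'\subset X$ induces an isomorphism on the \v Cech cohomology of every fixed set. Both spaces have the type of finite $\cG$-CW complexes, so Whitehead's theorem applies.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
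(1) By Lemma~\ref{lem:massive} and Proposition~\ref{prop:index}, $I^\mu_\lambda$ is stably $\cG$-equivalent to $(W^-\oplus M^-)^+\wedge\cV^+$. Since $\kappa>0$, the form part of $\cC^0_\lambda$ is $W^-$. The spinor part is the sum of the eigenspaces of $D^\circ$ for eigenvalues in $(-\Lambda,\kappa/2]$. The eigenvalues in $[0,\kappa/2]$ contribute $Q$. On $\cK$ we have $D^\circ=-\sigma Z$, so the negative eigenvalues contribute $M^-\oplus V_0$. Hence
\[
\cC^0_\lambda=W^-\oplus M^-\oplus V_0\oplus Q,
\]
and desuspending gives (1).

(2) Reversing the orientation reverses the flow. The equivariant Conley indices of a flow on a representation and of the reversed flow are dual with respect to that representation \cite{Cor}, \cite[Section 2]{Man16}. The nonpositive spaces of $l$ and $-l$ span this representation and meet in $\ker D$. This gives (2).

(3) In cases (N) and (P), the vector field $\cX_{1,0}=(*d,D^\circ)$ is linear. It is invertible, by Lemma~\ref{lem:vanish} with $A=0$ and $\gamma=0$. By Corollary~\ref{cor:continuation}, $I^\mu_\lambda$ is the sphere of its negative spectral subspace in $\cC^\mu_\lambda$.
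\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
A smooth action of a finite group on a closed Seifert manifold preserves a metric modeled on one of the six Seifert geometries \cite{MS,DL}. For $S^3$, $S^2\times\R$ and $\mathbb E^3$ we are in case (P), and we have just seen that the spectrum is a sphere. For $\mathrm{Nil}$, $\widetilde{SL}_2$ and $\mathbb H^2\times\R$, the vertical line field is preserved by all isometries and descends to a Seifert fibration, for which the metric is a Seifert metric \cite{Sco}. Then $G$ maps to $\cG$, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{The comparison map}

We recall what is needed from \cite[Sections 2.2, 2.3 and 5]{KPT25}. The plumbing $W_\Gamma$ is the minimal resolution of the disk bundle of $N$. It has a central sphere $S_c$ and one chain of spheres for each orbifold point. The lattice path consists of $\mathrm{Spin}^c$ structures with first Chern classes $K+2(l'_\s+x)$. The cycle $x$ passes through cycles $x(0),x(1),\dots$, where $x(n)$ has coefficient $n$ on $S_c$. To go from $x(n)$ to $x(n+1)$, one first adds $S_c$, which lowers the Dirac index by $\Delta_{Y,\s}(n)$. One then adds spheres in the arms, one at a time, and these steps do not change the index.

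The normalized lattice spectrum is the homotopy colimit of the equivariant index spheres along this path. The map $\cT=\cT_{S^1\times\Z_p}$ restricts on each sphere to the relative Bauer--Furuta map, and it is an $S^1$-equivariant equivalence. We use nothing else about $\cT$, so the choice of homotopies along the edges does not matter.

We compute with a Seifert metric and remove the correction term from both sides, so that the indices are Atiyah--Patodi--Singer indices. By charge conjugation we may replace all the $\mathrm{Spin}^c$ structures with their conjugates. These are the twists of the $\mathrm{Spin}^c$ structure of the complex surface $W_\Gamma$ by the line bundles $F(-x)$, where $c_1(F)=-l'_\s$. The notation of Section~\ref{sec:model} now refers to their common restriction to $Y$.

\begin{lem}\label{lem:indices}
The action of $T$ extends to each of these $\mathrm{Spin}^c$ structures. There is a virtual sum $R$ of the characters $\C_n$ such that the $T$-equivariant index at $x(n)$ is $R+V[n]$, and the steps in the arms do not change the $T$-equivariant index.
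\end{lem}

\begin{proof}
Let $C_0,\dots,C_\nu\subset W_\Gamma$ be the strict transforms of the fibers over $x_0,\dots,x_\nu$. The curve $C_0$ is dual to $S_c$, and $C_l$ is dual to the last sphere of the $l$th arm.

Consider an arm with self-intersections $-k_1,\dots,-k_d$ and dual classes $v_1^*,\dots,v_d^*$, and put $v_{d+1}^*=0$. For $2\le j\le d$, the $j$th sphere is Poincar\'e dual to $v^*_{j-1}-k_jv_j^*+v_{j+1}^*$. So modulo the spheres of the arm, $v_j^*\equiv n_{j+1}v_d^*$, where $n_j$ is the numerator of the continued fraction $[k_j,\dots,k_d]$ and $n_{d+1}=1$. Comparing with the definition of N\'emethi's invariants $(a_0,\dots,a_\nu)$ of $\s$ in \cite[Section 2.3]{KPT25}, we may take
\[
F=\cO\Bigl(a_0C_0+\sum a_lC_l+y\Bigr),
\]
where $y$ is a combination of spheres in the arms.

All the divisors here are invariant under the circle, so $T$ acts on every $F(-x)$. On $Y$ these bundles restrict equivariantly to the pullback of $\cO(a_0x_0+\sum a_lx_l)$. By N\'emethi's normalization this orbifold bundle is $E_{w_0}$, and $\Delta_{Y,\s}=\Delta$.

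By excision and the sequence $0\to F(-x-S)\to F(-x)\to F(-x)|_S\to0$, adding a sphere $S$ to $x$ lowers the equivariant index by $\chi_T(S,F(-x)|_S)$. For a step in an arm the ordinary Euler characteristic is zero. The bundle then has degree $-1$, and both cohomology groups vanish.

For the central step from $x(n)$, the Euler characteristic is $\Delta(n)$, and $T$ fixes $S_c$ pointwise. Near a general point of $S_c$, the bundle $F(-x(n))$ is generated by the $n$th power of a fiber coordinate of $N$. This restricts on $Y$ to a local section of $E_{w_0}\otimes N^{-n}$, so $T$ acts on the fiber by $\C_n$. The index therefore changes by $-\Delta(n)\C_n$, in agreement with \eqref{eq:step}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
A $\Z_p$-equivariant lift on $W_\Gamma$ is determined by its boundary value, and two lifts on $Y$ differ by a character \cite[Section 5.2]{KPT25}. So the structures used there are the restrictions of ours to a subgroup $S^1\times\Z_p\subset T$. By Lemma~\ref{lem:indices} and Theorem~\ref{thm:main}, $\cT$ is a stable map
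\[
\cT\colon\Sigma^R\cV^+\longrightarrow\Sigma^{R'}\cV^+,\qquad R'=-V_0-Q,
\]
between the restrictions of two $T$-spectra.

Choose $T$-invariant metrics and reference connections on $W_\Gamma$. The Bauer--Furuta maps $f_n\colon\Sigma^RV[n]^+\to\Sigma^{R'}\cV^+$ are then $T$-equivariant. Since $b_1(W_\Gamma)=b^+(W_\Gamma)=0$, on $S^1$-fixed points they come from linear isomorphisms, and so are $T$-equivalences there. In particular, $\cT$ is an equivalence on the fixed points of any subgroup that meets $S^1$ nontrivially.

\smallskip
\noindent\emph{Step 1: $R=R'$.} Fix $j\in\Z$, and let $H\subset T$ be the kernel of $\C_j$. The set $\cV^H$ is the linear space $\cK^H$, and it equals $V[n]^H$ for some vertex $n$ of the path. So $f_n^H$ is a stable $S^1$-map between complex representation spheres that has degree $\pm1$ on fixed points. Comparing Euler classes shows that the multiplicity of $\C_j$ in $R$ is at most its multiplicity in $R'$. Since $\cT$ is an underlying equivalence, $\dim R=\dim R'$. Hence $R=R'$, and we desuspend by $R$.

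\smallskip
\noindent\emph{Step 2: a torsion-free module.} It remains to treat the subgroups $H\subset S^1\times\Z_p$ of order $p$ with $H\cap S^1=1$. Put $X=(\cV^+)^H$. For $G=T$ or $G=S^1$, let $M_G(-)$ denote the reduced integral Borel cohomology of the Spanier--Whitehead dual. This is a covariant functor with values in modules over $H^*(BT)=\Z[U,S]$ or $H^*(BS^1)=\Z[U]$, respectively. On a representation sphere it is free of rank one, and a linear inclusion induces multiplication by the Euler class of the complement.

By the homotopy colimit description in Section~\ref{sec:model} and Mayer--Vietoris, there is an exact sequence
\[
0\longrightarrow H^*(BG)^{J}\longrightarrow H^*(BG)^{J+1}\longrightarrow M_G(X)\longrightarrow0 .
\]
The first map is a bidiagonal matrix of Euler classes. The generators of the middle term map to the classes $g_n$ of the spheres $(V[n]^H)^+$.

For $G=T$, the maximal minors of this matrix are, up to sign, the Euler classes of $\cK^H/V[n]^H$. They are products of the primes $U+jS$. They have no common factor, because each $\cK^0_w\oplus\cK^1_w$ in $\cK$ lies in some $V[n]$. So $M_T(X)$ is free after localizing at any prime of height one. It has projective dimension at most one, so its associated primes have height at most one. Thus $M_T(X)$ is torsion-free.

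\smallskip
\noindent\emph{Step 3: the map on fixed points.} The map $f_n^H$ and the inclusion $(V[n]^H)^+\subset X$ both have degree $\pm1$ on the $S^1$-fixed sphere. So their effects on the generator of $M_T$ agree up to sign after multiplication by the Euler class of $V[n]^H$. By Step 2, $f_n^H$ sends the generator to $\pm g_n\in M_T(X)$.

Restricting from $T$ to $S^1$, we find that $\cT^H$ sends $g_n$ to $\pm g_n$ in $M_{S^1}(X)$. It thus induces a surjective endomorphism of a finitely generated $\Z[U]$-module, which must be an isomorphism. By the Gysin sequence and duality, $\cT^H$ is an isomorphism on integral homology and cohomology. Whitehead's theorem completes the proof.
\end{proof}

\section{Fixed-point spectra}\label{sec:fixed}

\subsection{Orbifold and real Floer homotopy types}

Let $Y$ be as in Theorem~\ref{thm:main}(1). For $m\ge1$ and $k\in\Z$, put $G_{m,k}=\{(\zeta^{-k},\zeta)\mid\zeta^m=1\}\subset T$. We write $\Phi^H$ for geometric fixed points.

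\begin{cor}\label{cor:orbifold}
Let $Y'$ be the manifold underlying the orbifold $Y/\Z_m$. Up to suspension by a multiple of $\C$, the $S^1$-spectrum $\Phi^{G_{m,k}}SWF_T(Y,\s,g)$ is the lattice spectrum of the sequence $i\mapsto\Delta(k+mi)$. This is the Floer spectrum of $Y'$ in some $\mathrm{Spin}^c$ structure. In particular, for every prime $p\nmid ab$ and every $k$, the invariant $SWF^{(p),[k]}_{\mathrm{ofd}}(T_{a,b})$ of \cite{KPT25} is a suspension of $S^0$.
\end{cor}

\begin{proof}
Taking fixed points in \eqref{eq:model} keeps exactly the characters $\C_n$ with $n\equiv k\pmod m$. This proves the first statement.

Put $d_l=\gcd(m,p_l)$. The manifold $Y'$ is the circle bundle of $N'=\cO(me_0x_0+\sum(mq_l/d_l)x_l')$ over the orbifold with points $x'_l$ of orders $p_l/d_l$. Write $E_{w_0+k}=\cO(b_0x_0+\sum b_lx_l)$, and put $E'=\cO(b_0x_0+\sum\lfloor b_l/d_l\rfloor x'_l)$. Since
\[
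\Bigl\lfloor\frac{b_l-imq_l}{p_l}\Bigr\rfloor=\Bigl\lfloor\frac{\lfloor b_l/d_l\rfloor-imq_l/d_l}{p_l/d_l}\Bigr\rfloor ,
\]
we have $\Delta(k+mi)=\chi(E'\otimes N'^{-i})$. Now apply Theorem~\ref{thm:main} to $Y'$ with the $\mathrm{Spin}^c$ structure determined by $E'$.

For $p\nmid ab$, the $p$-fold cover branched over $T_{a,b}$ is $\Sigma(a,b,p)$. Its deck group lies in the Seifert circle, and $Y'=S^3$.
\end{proof}

\begin{cor}\label{cor:real}
Let $\mathcal I\in\cG$ be an antiunitary involution covering an isometry that reverses the fibers. Up to suspension, the real Floer spectrum $\Phi^{\mathcal I}SWF_\cG(Y,\s,g)$ is the $\{\pm1\}$-spectrum obtained from the lattice spectrum by replacing each complex line with the real sign representation. Its underlying spectrum is a wedge of spheres, with one sphere for each leaf and one for each simple angle of the graded root.
\end{cor}

This applies to the double branched cover of any Montesinos link of nonzero determinant, after mirroring if necessary.

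\begin{proof}
The involution $\mathcal I$ commutes with $\sigma$ and $Z$, so it is a real structure on each $\cK^j_w$. Thus $\cV^{\mathcal I}$ is the union of the real forms of the spaces $V[n]$.

Compose consecutive inclusions in the zigzag that point in the same direction, and discard the redundant ones at the ends. What remains is a zigzag of proper inclusions, from the spaces at the angles to the spaces at the leaves. Proper linear inclusions are nonequivariantly null-homotopic on one-point compactifications. So the homotopy colimit is the wedge of the leaf spheres and the suspended angle spheres.
\end{proof}

\subsection{Example: $\Sigma(2,3,19)$}

Here $w_0=-13/2$. For $0\le n\le13$, the nonzero values of \eqref{eq:Delta} are $\Delta(n)=1$ for $n=0,6,12$ and $\Delta(n)=-1$ for $n=1,7,13$. For $n>13$ we have $\Delta(n)\ge0$. So, up to suspension, the $T$-equivariant Floer spectrum is the compactification of
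\[
(\C_0\oplus\C_6\oplus\C_{12})\ \cup\ (\C_1\oplus\C_6\oplus\C_{12})\ \cup\ (\C_1\oplus\C_7\oplus\C_{12})\ \cup\ (\C_1\oplus\C_7\oplus\C_{13}).
\]
The element $j\in\mathrm{Pin}(2)$ exchanges $\C_n$ and $\C_{13-n}$, and the real structure covering complex conjugation preserves each line.

Reducing the labels modulo $p$ gives the model computed in \cite[Section 5.6]{KPT25}. It is observed there that the fixed sets of the model for $G_{2,0}$ and $G_{2,1}$ are spheres, while the corresponding statement for the Floer spectrum is explicitly not asserted. Theorem~\ref{thm:main} proves that statement. By contrast, the $G_{7,0}$-fixed set is $(\C_0\cup\C_7)^+$, which is not a sphere.

\end{document}
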